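\documentclass[12pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{Th}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\newtheorem{Def}{Definition}
\newtheorem{Rem}{Remark}
\newcommand{\pf}{\noindent{\it Proof:\ \ }}
\newcommand{\qed}{\hfill$\square$\par\medskip}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\s}{\sigma}
\newcommand{\n}{\nabla}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\SO}{\mathrm{SO}}
\numberwithin{equation}{section}

\title{Compact Einstein four-manifolds associated with\\ hyperbolic orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

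\begin{abstract}
\noindent
We construct compact Einstein four-manifolds of negative scalar curvature
and holonomy $\SO(4)$ which have nonzero signature and are not aspherical.
They are resolutions of hyperbolic orbifolds with isolated cyclic
singularities. The local model is a Taub-bolt-AdS metric, whose formula
differs by one term from that obtained by applying the HK/QK
correspondence to the Eguchi--Hanson metric. The curvature operator of the new metrics is negative
definite on self-dual forms. As an example, we obtain from the right-angled
$120$-cell Einstein manifolds of this kind whose fundamental groups are not
virtually K\"ahler.
\end{abstract}

\tableofcontents

\section*{Introduction}

By the work of Haydys \cite{Ha} and of Alekseevsky, Cort\'es and Mohaupt
\cite{ACM}, a hyper-K\"ahler manifold with a rotating Hamiltonian Killing
field determines a family of quaternionic K\"ahler metrics, one for each
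choice of the Hamiltonian. An explicit formula for this HK/QK correspondence
was found in \cite{ACDM}. It shows on which domains the new metric is
Riemannian and what the sign of its scalar curvature is. In dimension four
one can therefore turn a Ricci-flat metric into a negative Einstein metric.
The additive constant in the Hamiltonian then governs the topology of the
space on which the new metric closes up smoothly.

We consider the existence problem for compact Einstein four-manifolds of
negative scalar curvature. The Aubin--Yau theorem provides many K\"ahler
examples, see \cite{Be}. As far as we know, the examples which are not locally
K\"ahler come from three sources: hyperbolic manifolds, the Dehn fillings of
Anderson and Bamler \cite{An,Ba}, and the metrics of Fine and Premoselli
\cite{FPr} on Gromov--Thurston manifolds \cite{GT}, see also \cite{HJ}. All of
these are aspherical and have signature zero. This leaves open whether a
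compact negative Einstein four-manifold which is not locally K\"ahler can have
nonzero signature, or can contain an essential two-sphere.

A second question concerns the diagonal blocks $R_\pm=W_\pm+\frac{\scal}{12}$
of the curvature operator on $\Lambda^2=\Lambda^+\oplus\Lambda^-$. An Einstein
metric is quaternionic K\"ahler if $R_+$ is a multiple of the identity. The
open condition $R_+<0$ retains two features of the negative quaternionic
K\"ahler case. On a compact manifold such an Einstein metric is locally rigid,
by Fine, Krasnov and Singer \cite{FKS}, and its twistor space is symplectic
with $c_1=0$ \cite{Re,FPa}. The compact examples known to us are the real and
complex hyperbolic metrics and those of \cite{FPr,HJ}. They all have negative
sectional curvature, and one may ask whether the underlying manifold must
always admit such a metric.

In this paper we settle both questions. The final result is Theorem
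\ref{mainThm}, which produces Einstein metrics on resolutions of certain
arithmetic hyperbolic orbifolds. Together with Proposition \ref{KaehlerProp}
it gives:

\begin{Cor}\label{introCor}
There are infinitely many homotopy types of compact oriented four-manifolds
$M$ with the following properties.
\begin{enumerate}
\item[(i)] $M$ carries an Einstein metric with negative scalar curvature,
holonomy $\SO(4)$ and $R_+<0$.
\item[(ii)] The signature of $M$ is nonzero and $\pi_2(M)\neq 0$. In
particular, $M$ has no metric of nonpositive sectional curvature.
\item[(iii)] No finite cover of $M$ is homotopy equivalent to a compact
K\"ahler manifold.
\end{enumerate}
\end{Cor}

One might try to resolve a hyperbolic orbifold by gluing in a small
Eguchi--Hanson space. This is obstructed, by results of Biquard \cite{Bi} and
Ozuch \cite{Oz}. We use instead a Taub-bolt-AdS metric, which resembles
the image of the Eguchi--Hanson metric under
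the HK/QK correspondence. For the Hamiltonian parameter $c=k/(k-2)$, $k\ge3$,
this image is a complete quaternionic K\"ahler metric on the line bundle
$\mathcal{O}(-k)$ over $\bC P^1$. In Section \ref{modelSec} we add one term to
its explicit formula, so that it becomes asymptotic to $H^4/\bZ_k$, and show
that the inequality $R_+<0$ survives. In Section \ref{pertSec} this inequality
yields a perturbation theorem with constants independent of the volume. To
apply it we need orbifolds whose singular points are far apart, bounded in
number and all of the same orientation type. These are constructed in Section
\ref{orbSec}, and the gluing is done in Section \ref{glueSec}. Appendix
\ref{app} treats an example with $k=3$.

The local metrics themselves are not new. The quaternionic K\"ahler ones are
due to Pedersen \cite{Pe}, and the correspondence for the Eguchi--Hanson space
is discussed by Hitchin \cite{Hi}. Their Einstein deformations are the
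Taub-bolt-AdS metrics, see \cite{PP,MPS}. Fine and Panov \cite{FPa} already
studied definite connections over $\mathcal{O}(-k)$, and at the level of such
connections we do not claim the idea of resolving orbifolds as ours. The
scheme of inserting an explicit model into a large hyperbolic region and then
perturbing comes from \cite{An,FPr}.

Our Einstein metrics are not quaternionic K\"ahler. Whether every compact
quaternionic K\"ahler manifold of negative scalar curvature is locally
symmetric, see \cite{CRT,Ye}, is not decided here. We do show, by letting the
Hamiltonian parameter vary slowly, that our sequence of manifolds carries
metrics of uniformly bounded geometry which satisfy the quaternionic K\"ahler
equations up to an error tending uniformly to zero.

\section{HK/QK correspondence for the Eguchi--Hanson metric}\label{modelSec}

In this section we derive the local models and compute their curvature.
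Throughout the paper, compact manifolds are connected and have no boundary,
and the curvature operator is the identity on the unit sphere.

Let $\s_1,\s_2,\s_3$ be an invariant coframe on $S^3\subset\bC^2$ with
$d\s_i=\s_j\wedge\s_l$ for every cyclic permutation $(i,j,l)$ of $(1,2,3)$,
such that $\s_3$ is twice the standard contact form. The unit round metric is
$\frac14\sum\s_i^2$. The group $\bZ_k$ acts on $\bC^2$ by scalars, so $\s_3$
has integral $4\pi/k$ over the fibres of $S^3/\bZ_k\to\bC P^1$. A metric
\begin{equation}\label{ansatz}
dt^2+A^2(\s_1^2+\s_2^2)+B^2\s_3^2,
\end{equation}
with positive functions $A(t)$, $B(t)$, will be oriented by
$dt\wedge\s_1\wedge\s_2\wedge\s_3$. For $A=B=t/2$ this is the complex
orientation of $\bC^2$. A frame of $\Lambda^+$ is given by
\begin{align*}
\Sigma_1&=A\,dt\wedge\s_1+AB\,\s_2\wedge\s_3,\\
\Sigma_2&=A\,dt\wedge\s_2+AB\,\s_3\wedge\s_1,\\
\Sigma_3&=B\,dt\wedge\s_3+A^2\s_1\wedge\s_2 .
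\end{align*}

\subsection{The quaternionic K\"ahler metric}

We first recall \cite[Thm.\ 2]{ACDM}. Let $(g,J_1,J_2,J_3)$ be a
hyper-K\"ahler structure with K\"ahler forms
$\omega_i=g(J_i\cdot,\cdot)$. Let $Z$ be a nowhere vanishing Killing field with
$\mathcal{L}_ZJ_2=-2J_3$ and $\iota_Z\omega_1=-df$. Assume that $f$ and
$f_1=f-\frac12g(Z,Z)$ have no zeros. Let $P$ be a principal circle bundle with
fundamental field $X_P$ and a connection $\eta$ of curvature
$\omega_1-\frac12dZ^\flat$, and put
\[
\theta_0=-\tfrac12df,\quad \theta_1=\eta+\tfrac12Z^\flat,\quad
\theta_2=\tfrac12\iota_Z\omega_3,\quad \theta_3=-\tfrac12\iota_Z\omega_2 .
\]
Write $\tilde Z$ for the horizontal lift of $Z$. Then, on every hypersurface
of $P$ transversal to $\tilde Z+f_1X_P$, the tensor
\begin{equation}\label{HKQK}
g'=\frac{1}{2|f|}\Big(g+\frac{2}{f_1}\eta^2-\frac2f\sum_{i=0}^3\theta_i^2\Big)
\end{equation}
is a possibly indefinite quaternionic K\"ahler metric. In dimension four its
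Ricci tensor is $12\,(\mathrm{sgn}\,f)\,g'$.

We apply this to the Eguchi--Hanson metric, written on $\{z>1\}\times S^3$ as
\[
g=\frac{z\,dz^2}{2(z^2-1)}+\frac z2(\s_1^2+\s_2^2)+\frac{z^2-1}{2z}\s_3^2 .
\]
Its K\"ahler forms are $(\omega_1,\omega_2,\omega_3)=(\Sigma_3,\Sigma_1,\Sigma_2)$.
We take for $Z$ the Hopf field with $\s_3(Z)=2$. Its Hamiltonians are $f=z-c$,
$c\in\bR$. To state the result we introduce, for $a>0$ and $\mu\in\bR$,
\begin{align}
g_{a,\mu}&=a(x^2-1)\Big(\frac{dx^2}{\Phi}+\s_1^2+\s_2^2\Big)
+\frac{4a\,\Phi}{x^2-1}\,\s_3^2,\label{family}\\
\Phi&=(x+1)^2\big(a(x+1)(x-3)+1\big)-2\mu x.\label{Phi}
\end{align}
This is a Riemannian metric wherever $x^2>1$ and $\Phi>0$.

\begin{Prop}\label{QKProp}
Let $c>1$. On the domain $\{1<z<c\}$ the metric \eqref{HKQK} associated with
$f=z-c$ satisfies $4g'=g_{a,0}$, where
\begin{equation}\label{change}
a=\frac{c^2}{4(c^2-1)},\qquad x+1=\frac{2(c^2-1)}{c\,(c-z)} .
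\end{equation}
\end{Prop}

\pf We have $\omega_1=d(\frac z2\s_3)$, $Z^\flat=(z-\frac1z)\s_3$ and
$f_1=\frac1z-c$. On the trivial circle bundle with fibre coordinate $s$ we may
take $\eta=ds+\frac{1}{2z}\s_3$. Then $\tilde Z+f_1X_P=Z-c\,\partial_s$ is
transversal to $\{s=0\}$, and on this hypersurface
\[
\theta_0=-\frac{dz}{2},\qquad \theta_1=\frac z2\s_3,\qquad
\theta_2^2+\theta_3^2=\frac{z^2-1}{4}(\s_1^2+\s_2^2).
\]
Substituting in \eqref{HKQK} gives
\[
4g'=\frac{1}{(c-z)^2}\left[(cz-1)\Big(\frac{dz^2}{z^2-1}+\s_1^2+\s_2^2\Big)
+\frac{c^2(z^2-1)}{cz-1}\,\s_3^2\right].
\]
Under \eqref{change}, and for $\mu=0$,
\[
a(x^2-1)=\frac{cz-1}{(c-z)^2},\quad 2a(x+1)=\frac{c}{c-z},\quad
\frac{\Phi}{(x+1)^2}=\frac{z^2-1}{(c-z)^2},\quad
\frac{dx}{x+1}=\frac{dz}{c-z}.
\]
These identities transform the last metric into \eqref{family}. \qed

As $c\to\infty$ we have $a\to\frac14$. For $a=\frac14$,
\begin{equation}\label{roundPhi}
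\Phi=\tfrac14(x^2-1)^2-2\mu x,
\end{equation}
and $g_{1/4,0}$ is the metric of $H^4$ in polar coordinates, with $x$ the
hyperbolic cosine of the distance to the origin. For finite $c$ the conformal
infinity $[\s_1^2+\s_2^2+4a\s_3^2]$ is not round. The term $-2\mu x$ in
\eqref{Phi} will allow us to keep $a=\frac14$ without losing the topology.

\subsection{The Einstein deformation}

\begin{Lem}\label{curvLem}
The metric $g_{a,\mu}$ satisfies $\Ric=-3g_{a,\mu}$. The eigenvalues of $R_+$
are
\[
-1-w_+,\quad -1-w_+,\quad -1+2w_+,\qquad\text{where}\quad
w_+=\frac{\mu}{a(x+1)^3}.
\]
If $a=\frac14$, those of $R_-$ are given by the same expressions with
$w_-=4\mu/(x-1)^3$ in place of $w_+$.
\end{Lem}

\pf For a metric \eqref{ansatz}, the connection forms $\alpha_i$ of
$\Lambda^+$ are determined by
$d\Sigma_i=\alpha_j\wedge\Sigma_l-\alpha_l\wedge\Sigma_j$. They are
$\alpha_1=p\s_1$, $\alpha_2=p\s_2$, $\alpha_3=q\s_3$, with
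\begin{equation}\label{pq}
p=\frac{B}{2A}-\dot A,\qquad q=1-\dot B-\frac{B^2}{2A^2}.
\end{equation}
The curvature operator maps $\Sigma_i$ to
$\Omega_i=d\alpha_i-\alpha_j\wedge\alpha_l$. We find
\[
\Omega_1=\dot p\,dt\wedge\s_1+p(1-q)\,\s_2\wedge\s_3,\qquad
\Omega_3=\dot q\,dt\wedge\s_3+(q-p^2)\,\s_1\wedge\s_2,
\]
and $\Omega_2$ is analogous to $\Omega_1$. For \eqref{family} we have
$A^2=a(x^2-1)$, $AB=2a\sqrt\Phi$ and $B\,dt=2a\,dx$. With $y=x+1$ this gives
\begin{equation}\label{pq2}
p=-\frac{\sqrt\Phi}{y},\qquad p^2=ay^2-4ay+1-\frac{2\mu(y-1)}{y^2},\qquad
q=1-2ay-\frac{2\mu}{y^2}.
\end{equation}
Consequently
\[
\frac{\dot p}{A}=\frac{p(1-q)}{AB}=-1-w_+,\qquad
\frac{\dot q}{B}=\frac{q-p^2}{A^2}=-1+2w_+ .
\]
So the curvature operator preserves $\Lambda^+$, which is the Einstein
condition, and $\scal=4\,\mathrm{tr}R_+=-12$. The computation is equally valid
for $x<-1$. By \eqref{roundPhi}, the substitution $(x,\mu)\mapsto(-x,-\mu)$
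preserves the metric when $a=\frac14$. It reverses the orientation, which
gives the last statement. \qed

Let $X_k$ be the total space of $\mathcal{O}(-k)\to\bC P^1$ with its complex
orientation. The complement of its zero section is
$(\bC^2\setminus\{0\})/\bZ_k$.

\begin{Prop}\label{capProp}
Let $k\ge3$.
\begin{enumerate}
\item[(i)] For $c=k/(k-2)$, that is for $a=a_k:=k^2/(16(k-1))$, the metric
$g_{a_k,0}$ on $\{x>3-\frac4k\}\times S^3/\bZ_k$ extends to a complete
quaternionic K\"ahler metric on $X_k$.
\item[(ii)] Put
\[
x_k=\frac{k+\sqrt{k^2-3}}{3},\qquad \mu_k=\frac{(x_k^2-1)^2}{8x_k},\qquad
\kappa_k=\frac{3x_k-1}{x_k(x_k+1)}\in(0,1).
\]
The metric $g_{1/4,\mu_k}$ on $\{x>x_k\}\times S^3/\bZ_k$ extends to a
complete Einstein metric on $X_k$, which satisfies $R_+\le-\kappa_k$ and
\begin{equation}\label{sigInt}
\frac{1}{12\pi^2}\int_{X_k}\big(|W_+|^2-|W_-|^2\big)=-\frac{k^2+2}{3k}.
\end{equation}
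\end{enumerate}
\end{Prop}

\pf Suppose that $x_0>1$ is a simple zero of $\Phi$ and that $\Phi>0$ on
$(x_0,\infty)$. Measure $t$ from $x_0$. Then $x$ and $A$ are smooth even
functions of $t$, and $B$ is a smooth odd function. Hence the metric extends
smoothly over the zero section of $X_k$ if $\dot B(0)=k/2$. By \eqref{pq} and
\eqref{pq2} this condition reads
\begin{equation}\label{smooth}
a(x_0+1)+\frac{\mu}{(x_0+1)^2}=\frac k4 .
\end{equation}
The extension is complete, because $dt\sim dx/x$ as $x\to\infty$.

In case (i), $\Phi/(x+1)^2$ has positive derivative for $x>1$ and vanishes at
$x_0=3-4/k>1$, where \eqref{smooth} holds. In case (ii), $\Phi/x$ has positive
derivative for $x>1$ and vanishes at $x_k>1$. Here \eqref{smooth} becomes
$3x_k+x_k^{-1}=2k$, which is true. Since $\mu_k>0$, Lemma \ref{curvLem} shows
that the largest eigenvalue of $R_+$ is at most
\[
-1+\frac{8\mu_k}{(x_k+1)^3}=-1+\frac{(x_k-1)^2}{x_k(x_k+1)}=-\kappa_k .
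\]
Finally, $|W_\pm|^2=6w_\pm^2$, and integrating the volume form over
$S^3/\bZ_k$ gives $\frac{2\pi^2}{k}(x^2-1)\,dx$. So the left-hand side of
\eqref{sigInt} equals
\[
\frac{16\mu_k^2}{k}\int_{x_k}^\infty
\left(\frac{x-1}{(x+1)^5}-\frac{x+1}{(x-1)^5}\right)dx
=-\frac{9x_k^4+14x_k^2+1}{12k\,x_k^2}
=-\frac{(3x_k+x_k^{-1})^2+8}{12k},
\]
which is $-(k^2+2)/(3k)$. \qed

\section{The Einstein operator revisited}\label{pertSec}

In this section we show that an approximate Einstein metric with $R_+<0$ can
be corrected to an exact one. No sign condition is imposed on $R_-$. The
Weitzenb\"ock argument below is known from the half conformally flat case, see
\cite{BR,Bi}, and the rigidity of Einstein metrics with $R_+<0$ is the main
result of \cite{FKS}. We need a quantitative form for metrics which are not
quite Einstein. As in \cite{Be}, the Lichnerowicz Laplacian on symmetric
two-tensors is
\[
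\Delta_Lh=\n^*\n h-2\mathring{R}h+\Ric\circ h+h\circ\Ric,
\qquad \mathring{R}g=\Ric .
\]

\begin{Lem}\label{gapLem}
There is a universal constant $C_0$ with the following property. Let $(M,g)$
be a compact oriented Riemannian four-manifold with $R_+\le-\kappa$, where
$0<\kappa\le1$, and let $E=\Ric+3g$. Then every symmetric two-tensor $h$
satisfies
\[
\langle(\Delta_L+6)h,h\rangle_{L^2}\ge
\big(2\kappa-C_0\sup|E|\big)\,\|h\|_{L^2}^2 .
\]
\end{Lem}

\pf We write $\equiv$ for equality up to an operator of order zero which
depends linearly and universally on $E$. Thus
$\Delta_L+6\equiv\n^*\n-2\mathring R$. Up to such terms, this operator
preserves the decomposition into multiples of $g$ and trace-free tensors. On
multiples of $g$ it is $\equiv\n^*\n+6$.

Composition of skew-symmetric endomorphisms identifies
$\Lambda^+\otimes\Lambda^-$ with the trace-free symmetric tensors. We claim
that under this identification
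\begin{equation}\label{Rring}
\mathring R\equiv R_+\otimes1+1\otimes R_-+3 .
\end{equation}
It suffices to check this for an algebraic curvature tensor with $E=0$. Choose
an oriented orthonormal basis $e_0,\dots,e_3$ such that the standard bases of
$\Lambda^\pm$ diagonalize $R_\pm$. Let $\lambda_\pm$ be the eigenvalue of
$e^{01}\pm e^{23}$. The product of these two forms is
$\pm\,\mathrm{diag}(1,1,-1,-1)$. It is an eigenvector of $\mathring R$, and in
terms of sectional curvatures its eigenvalue is
\[
K_{01}-K_{02}-K_{03}=2K_{01}+3=\lambda_++\lambda_-+3 .
\]
Every pair of eigenvectors can be put in this position, so \eqref{Rring}
follows.

Now regard a section of $\Lambda^+\otimes\Lambda^-$ as an anti-self-dual form
with values in $\Lambda^+$. On such forms the Weitzenb\"ock formula for
$\Delta=d^\n(d^\n)^*+(d^\n)^*d^\n$ is
\[
\Delta\equiv\n^*\n-2(1\otimes W_-)+\tfrac{\scal}{3}
\equiv\n^*\n-2(1\otimes R_-)-6 .
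\]
Indeed, the curvature of the coefficient bundle enters only through its
anti-self-dual part, and for $\Lambda^+$ this part is given by the trace-free
Ricci tensor. Comparing with \eqref{Rring}, we obtain
\[
\Delta_L+6\equiv\Delta-2(R_+\otimes1)
\]
on trace-free tensors. Since $\Delta\ge0$, the lemma follows. \qed

\begin{Def}
A sequence of Riemannian manifolds has \textsf{uniformly bounded geometry} if
the injectivity radii have a positive lower bound and, for every $m\ge0$, the
$m$-th covariant derivatives of the curvature tensors have a common bound.
\end{Def}

We denote by $\|\cdot\|_m$ the Sobolev norm with $m$ derivatives in $L^2$.

\begin{Th}\label{pertThm}
Let $(M_j,g_j)$ be compact oriented four-manifolds of uniformly bounded
geometry. Assume that $R_+(g_j)\le-\kappa$ for a fixed $\kappa\in(0,1]$ and
that
\[
\epsilon_j:=\|\Ric(g_j)+3g_j\|_3\longrightarrow0 .
\]
Then for large $j$ there is a smooth metric $\hat g_j$ on $M_j$ with
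$\Ric(\hat g_j)=-3\hat g_j$, and $\|\hat g_j-g_j\|_{C^2}\to0$.
\end{Th}

\pf Write $g=g_j$. In dimension four one has
$\|h\|_{C^0}\le C\|h\|_3$, $\|h\|_{C^2}\le C\|h\|_5$ and
$\|h\otimes h'\|_3\le C\|h\|_3\|h'\|_3$, as well as the elliptic estimate
\[
\|h\|_5\le C\big(\|(\Delta_L+6)h\|_3+\|h\|_0\big).
\]
Here and below $C$ is independent of $j$. In fact, these estimates follow from
the local ones on a cover by balls of fixed radius and bounded multiplicity.
In particular $\sup|\Ric+3g|\le C\epsilon_j$. By Lemma \ref{gapLem}, the
self-adjoint elliptic operator $L=\frac12(\Delta_L+6)$ satisfies
$L\ge\kappa/2$ for large $j$. It is therefore invertible, and
$\|L^{-1}u\|_5\le C\|u\|_3$.

Let $\beta_g=\delta_g+\frac12d\,\mathrm{tr}_g$ be the Bianchi operator, and
consider
\[
\Psi(h)=\Ric(g+h)+3(g+h)+\delta^*_{g+h}\beta_gh .
\]
By the variation formula for the Ricci tensor \cite[Thm.\ 1.174]{Be},
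$\Psi(h)=\Psi(0)+Lh+Q(h)$. The remainder $Q(h)$ is a sum of contractions of
$h\otimes\n^2h$ and $\n h\otimes\n h$, with coefficients which are universal
smooth functions of $h$. Hence, on a ball of fixed radius about $0$,
\[
\|Q(h)-Q(h')\|_3\le C\big(\|h\|_5+\|h'\|_5\big)\|h-h'\|_5 .
\]
For large $j$, the map $h\mapsto-L^{-1}(\Psi(0)+Q(h))$ is thus a contraction
of a ball $\{\|h\|_5\le C\epsilon_j\}$ into itself. Its fixed point $h$ solves
$\Psi(h)=0$. It is of class $C^{2,1/2}$ and small, so it is smooth by elliptic
regularity.

Put $\hat g=g+h$ and $\xi=\beta_gh$. The operator $\beta_{\hat g}$ annihilates
$\hat g$ and $\Ric(\hat g)$. Applying it to $\Psi(h)=0$ gives
\[
0=2\beta_{\hat g}\delta^*_{\hat g}\xi=\hat\n^*\hat\n\xi-\Ric(\hat g)\xi .
\]
Since $h$ is small in $C^2$, $\Ric(\hat g)$ is negative definite. Integration
by parts gives $\xi=0$, and therefore $\Ric(\hat g)=-3\hat g$. \qed

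\section{Hyperbolic orbifolds with isolated singularities}\label{orbSec}

In this section we construct the orbifolds to be resolved. The error in
Theorem \ref{pertThm} is an integral over the whole manifold, so we have to
keep the number of singular points bounded while moving them apart.

\subsection{Standard lattices}

\begin{Def}
An isometry of the oriented space $H^4$ is of \textsf{type $k$} if it fixes a
point and acts on the tangent space there as multiplication by a primitive
$k$-th root of unity, with respect to an orthogonal complex structure inducing
the orientation. A singular point of an oriented hyperbolic orbifold is of
type $k$ if its local group is generated by such an isometry.
\end{Def}

Let $F\subset\bR$ be a totally real number field, $F\neq\bQ$, with ring of
integers $\fo$. Let $b$ be an $\fo$-valued symmetric bilinear form on $\fo^5$
which has signature $(4,1)$ and is positive definite under all other
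embeddings of $F$. We identify $H^4$ with the set of negative lines of $b$ in
$\bR^5$. A subgroup $\Gamma$ of finite index in
$\SO_0(b)\cap\mathrm{GL}_5(\fo)$ will be called a \textsf{standard lattice}.
It is classical that $\Gamma$ is discrete and cocompact. In particular, it has
finitely many conjugacy classes of elements of finite order.

We use two deeper facts. Standard lattices are virtually compact special
\cite{BHW,HW}. Word hyperbolic groups which are virtually compact special,
with or without torsion, are conjugacy separable \cite{MZ}. Together they give:
\begin{equation}\label{conjsep}
\parbox{0.8\textwidth}{\it Two elements of a standard lattice which are not
conjugate have non-conjugate images in some finite quotient.}
\end{equation}

\begin{Lem}\label{latticeLem}
For every $k\ge3$ there is a standard lattice which contains an element of
type $k$, for one of the two orientations of $H^4$.
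\end{Lem}

\pf Choose $F\neq\bQ$ containing $\lambda=2\cos(2\pi/k)$, and choose
$d\in\fo$ positive with all other conjugates negative. Put
\[
b(u,u)=-d\,u_0^2+2(u_1^2-\lambda u_1u_2+u_2^2)+2(u_3^2-\lambda u_3u_4+u_4^2).
\]
All conjugates of $\lambda$ lie in $(-2,2)$, so $b$ has the required
signatures. The map
$u\mapsto(u_0,\lambda u_1-u_2,u_1,\lambda u_3-u_4,u_3)$ preserves $b$. It
fixes a negative vector and rotates two orthogonal positive planes by the
angle $2\pi/k$. \qed

\subsection{Separating the singular points}

\begin{Th}\label{orbThm}
Let $k$ be an odd prime and $\Gamma$ a standard lattice containing an element
$\gamma$ of type $k$. There are subgroups $\Gamma_j\subset\Gamma$ of finite
index, $j=1,2,\dots$, such that the orbifolds $O_j=\Gamma_j\backslash H^4$
have the following properties.
\begin{enumerate}
\item[(i)] Every element of finite order in $\Gamma_j$ is conjugate in
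$\Gamma$ to a power of $\gamma$. All singular points of $O_j$ are of type $k$.
\item[(ii)] The number $N_j$ of singular points is positive and bounded
independently of $j$.
\item[(iii)] The balls of radius $j$ about the singular points are disjoint.
Each is the quotient by $\bZ_k$ of a ball of radius $j$ in $H^4$.
\item[(iv)] At distance at least $1$ from the singular points, the injectivity
radius has a positive lower bound independent of $j$.
\end{enumerate}
\end{Th}

\pf By \eqref{conjsep} there is a homomorphism $\varphi$ from $\Gamma$ onto a
finite group under which the conjugacy classes of elements of finite order,
including the trivial class, remain distinct. Put
$\Gamma_0=\varphi^{-1}(\langle\varphi(\gamma)\rangle)$. If $\delta\in\Gamma_0$
has finite order, then $\varphi(\delta)=\varphi(\gamma^m)$ for some $m$, so
$\delta$ is conjugate in $\Gamma$ to $\gamma^m$. Since $k$ is prime and
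$\Gamma$ preserves the orientation, $\delta$ is trivial or of type $k$.
Moreover, $\varphi$ embeds every finite subgroup of $\Gamma_0$ into $\bZ_k$.
Thus (i) holds for every subgroup of $\Gamma_0$. Let $N_0$ be the number of
singular points of the compact orbifold $O_0=\Gamma_0\backslash H^4$.

The fixed line of $\gamma$ is defined over $F$, so it is spanned by a vector
$v\in\fo^5$ with $b(v,v)<0$. For $g\in\Gamma$ we have
\[
b(v,gv)=b(v,v)\cosh\mathrm{dist}([v],[gv]).
\]
Only finitely many $g\in\Gamma$ satisfy $0<\mathrm{dist}([v],[gv])\le2j$. For
each of them $b(v,gv)^2-b(v,v)^2$ is a nonzero element of $\fo$. Choose a
maximal ideal $\fp\subset\fo$ which contains none of these elements and does
not contain $k\,b(v,v)$. Denote reduction modulo $\fp$ by a bar, and define
\[
\Gamma_j=\{g\in\Gamma_0\mid \bar g\bar v=\bar v\}.
\]
This subgroup has finite index and contains $\gamma$. In particular $N_j\ge1$.

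Let $\delta=g\gamma^mg^{-1}$ be a nontrivial element of finite order in
$\Gamma_0$, where $g\in\Gamma$. It fixes $w=gv$. Its characteristic polynomial
is $(T-1)(T^2-\lambda T+1)^2$, where $\lambda=\zeta+\zeta^{-1}\in\fo$ for a
primitive $k$-th root of unity $\zeta$. The number
$2-\lambda=(1-\zeta)(1-\zeta^{-1})$ divides $k$, so it is not in $\fp$. Hence
$1$ is a simple eigenvalue of $\bar\delta$, with eigenvector $\bar w$. The
reduced quadratic form takes the same nonzero value on all vectors of the
orbit $\Gamma\bar v$. It follows that
\begin{equation}\label{twoFix}
\text{the only vectors in $\Gamma\bar v$ which can be fixed by $\bar\delta$
are $\pm\bar w$.}
\end{equation}

Consider a singular point of $O_0$ with local group $\langle\delta\rangle$.
The singular points of $O_j$ above it correspond to the fixed points of
$\delta$ on $\Gamma_0/\Gamma_j=\Gamma_0\bar v$. By \eqref{twoFix} there are at
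most two. So $N_j\le2N_0$, which proves (ii).

Next let $[w]\neq[w']$, with $w,w'\in\Gamma v$, be points of $H^4$ whose
stabilizers in $\Gamma_j$ are nontrivial. These stabilizers fix $\bar v$, so
\eqref{twoFix} gives $\bar w=\pm\bar v$ and $\bar w'=\pm\bar v$. Therefore
$b(w,w')^2-b(v,v)^2\in\fp$. By the choice of $\fp$, the two points have
distance greater than $2j$. This proves (iii).

Finally, the translation lengths of the elements of infinite order in $\Gamma$
have a positive lower bound, by cocompactness. An element of type $k$ moves
every point at distance at least $1$ from its fixed point by at least a
positive constant depending only on $k$. This proves (iv). \qed

\section{Einstein metrics on the resolutions}\label{glueSec}

In this section we combine the preceding results. Fix an odd prime $k$ and
orbifolds $O_j$ as in Theorem \ref{orbThm}. They exist by Lemma
\ref{latticeLem}. A neighbourhood of each singular point is identified,
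preserving the orientation, with a neighbourhood of the origin in
$\bC^2/\bZ_k$. Let $M_j$ be the compact oriented manifold obtained by
performing the resolution $X_k\to\bC^2/\bZ_k$ at each of these points.

\begin{Th}\label{mainThm}
For all sufficiently large $j$ the following statements hold.
\begin{enumerate}
\item[(i)] $M_j$ carries a metric $\hat g_j$ with
$\Ric(\hat g_j)=-3\hat g_j$, $R_+<0$ and holonomy $\SO(4)$.
\item[(ii)] $\pi_2(M_j)\neq0$, and the signature of $M_j$ is
\[
\tau(M_j)=-N_j\,\frac{k^2+2}{3k}<0 .
\]
The Euler characteristic of $M_j$ tends to infinity with $j$.
\item[(iii)] The manifolds $M_j$ also carry metrics $g_j'$ of uniformly
bounded geometry such that
\[
\sup\big(|\Ric(g_j')+3g_j'|+|W_+(g_j')|\big)\longrightarrow0 .
\]
\end{enumerate}
\end{Th}

\pf Put $T=j/3$, and fix a smooth function $\psi:\bR\to[0,1]$ with $\psi=1$ on
$(-\infty,1]$ and $\psi=0$ on $[2,\infty)$. On the ball of radius $j$ about a
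singular point the hyperbolic metric is $g_{1/4,0}$, with $1<x<\cosh j$. For
large $j$ we have $2e^T<e^{2T}<\cosh j$.

(i) On each of these balls we replace the hyperbolic metric by the expression
\eqref{family} with
\[
a=\tfrac14,\qquad \mu=\mu_k\,\psi(e^{-T}x),\qquad x\ge x_k .
\]
By Proposition \ref{capProp} this defines a smooth metric $g_j$ on $M_j$. It
agrees with the model $g_{1/4,\mu_k}$ for $x\le e^T$, and with the hyperbolic
metric for $x\ge2e^T$ and outside the balls.

Consider one of the $N_j$ shells $\{e^T\le x\le2e^T\}$. By \eqref{roundPhi},
the function $4\Phi/(x^2-1)^2-1$ is $O(e^{-3T})$ there, and so are all its
derivatives with respect to $x\partial_x$. The tensors $dx^2/(x^2-1)$ and
$(x^2-1)\s_3^2$ are bounded on $\{x\ge2\}\subset H^4$, together with all their
covariant derivatives. Hence, with respect to the hyperbolic metric,
\begin{equation}\label{shell}
|\n^m(g_j-g_{1/4,0})|\le C_me^{-3T}\qquad(m\ge0)
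\end{equation}
on the shell. The volume of the shell is $O(e^{3T})$, and $g_j$ is Einstein
outside the shells. As $N_j$ is bounded, we obtain
\[
\|\Ric(g_j)+3g_j\|_3^2\le CN_j\,e^{-6T}e^{3T}\longrightarrow0 .
\]
In the same way, the fixed model metric differs from the hyperbolic one by
$O(x^{-3})$ with all derivatives, so it has bounded geometry. By \eqref{shell}
and Theorem \ref{orbThm}(iv), the sequence $(M_j,g_j)$ has uniformly bounded
geometry. Moreover $R_+\le-\kappa_k$ on the model regions, and
$R_+=-\mathrm{Id}+O(e^{-3T})$ elsewhere. Since $\kappa_k<1$, we have
$R_+(g_j)\le-\kappa_k$ for large $j$. Here it is essential that all singular
points have the same orientation type.

Theorem \ref{pertThm} now provides Einstein metrics $\hat g_j$ with
$\|\hat g_j-g_j\|_{C^2}\to0$. Thus $R_+(\hat g_j)<0$ for large $j$. Outside
the balls the curvature operator of $\hat g_j$ is close to $-\mathrm{Id}$, and
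hence surjective. Its image lies in the holonomy algebra, so the holonomy
group is $\SO(4)$.

(ii) The zero section of $X_k$ is a sphere in $M_j$ with self-intersection
$-k$, so it is not null-homotopic. We evaluate the signature formula on $g_j$.
By \eqref{sigInt} and \eqref{shell},
\[
\tau(M_j)=\frac{1}{12\pi^2}\int_{M_j}\big(|W_+|^2-|W_-|^2\big)
=-N_j\frac{k^2+2}{3k}+O(e^{-3T}).
\]
The error term lies in $\frac{1}{3k}\bZ$, so it vanishes for large $j$. The
orbifold Gauss--Bonnet formula gives
\[
\chi(M_j)=\frac{3}{4\pi^2}\mathrm{vol}(O_j)+N_j\Big(2-\frac1k\Big),
\]
and this tends to infinity by Theorem \ref{orbThm}(iii).

(iii) This time we stay in the family of Proposition \ref{QKProp} and move the
Hamiltonian parameter slowly from $c=k/(k-2)$ to $c=\infty$. That is, on each
ball we use \eqref{family} with
\[
\mu=0,\qquad a=\tfrac14+\big(a_k-\tfrac14\big)\psi\big(T^{-1}\log x\big),
\qquad x\ge3-\tfrac4k .
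\]
By Proposition \ref{capProp}(i) we obtain a smooth metric $g_j'$ on $M_j$. It
satisfies $\Ric=-3g_j'$ and $W_+=0$ outside the regions $\{T\le r\le2T\}$,
where $r=\log x$. On these regions
\[
g_j'=(1+\varepsilon_0)\,dr^2
+a\,e^{2r}(1+\varepsilon_1)(\s_1^2+\s_2^2)
+4a^2e^{2r}(1+\varepsilon_2)\,\s_3^2,
\]
where the functions $\varepsilon_i(r)$ are $O(e^{-2r})$ with all derivatives.
The function $a$ takes values in $[\frac14,a_k]$, and all its derivatives with
respect to $r$ are $O(1/T)$. So the level sets of $r$ have curvature
$O(e^{-2T})$, and their shape operators differ from the identity by $O(1/T)$,
with all derivatives. By the Gauss, Codazzi and Riccati equations the
curvature operator is $-\mathrm{Id}+O(1/T)$ there, again with all derivatives.
Together with Theorem \ref{orbThm}(iv) this proves (iii). \qed

\begin{Rem}
{\rm By Lemma \ref{gapLem} the metrics $\hat g_j$ are strictly linearly
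stable. This does not follow from Koiso's theorem on negative sectional
curvature \cite{Ko}, because $M_j$ has no metric of nonpositive curvature. By
\cite{Re,FPa}, the Levi-Civita connection on $\Lambda^+$ is a negative
definite connection, and the twistor space of $M_j$ is a compact symplectic
six-manifold with $c_1=0$.}
\end{Rem}

\begin{Rem}
{\rm There is no conflict with the obstructions of \cite{Bi,Oz}, which concern
Einstein metrics degenerating to an orbifold. The exceptional spheres of
$(M_j,\hat g_j)$ do not shrink, since their areas tend to $\pi(x_k^2-1)$. For
$k=2$ the formulas of Proposition \ref{capProp} give $c=\infty$ and $x_k=1$,
so both models reduce to the orbifold $H^4/\bZ_2$.}
\end{Rem}

\appendix
\section{An example from the right-angled 120-cell}\label{app}

Here we choose the lattice for $k=3$ in such a way that the manifolds $M_j$
can also be distinguished topologically from K\"ahler surfaces.

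Let $W$ be the group generated by the reflections in the facets of the regular
right-angled $120$-cell in $H^4$. Seen from the centre, the midpoints of the
facets lie in the directions of the $120$ unit quaternions of the binary
icosahedral group $I^*$. Two facets are adjacent exactly when these directions
make the angle $\pi/5$. So $W$ is generated by involutions $s_u$, $u\in I^*$,
and its remaining defining relations say that $s_u$ and $s_{u'}$ commute when
$u$ and $u'$ are adjacent.

Let $\gamma$ be the symmetry given by left multiplication with an element of
order $3$ in $I^*$. It is of type $3$ for a suitable orientation. Let $\Gamma$
be the orientation preserving subgroup of $W\rtimes\langle\gamma\rangle$. It
has finite index in the Coxeter simplex group $[5,3,3,4]$. If the simple roots
of that group are given the squared lengths $2,2,2,2,4$, then their Gram
matrix and the simple reflections have entries in $\bZ[\frac{1+\sqrt5}{2}]$,
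and the Galois conjugate of the Gram matrix is positive definite. Hence
$\Gamma$ is a standard lattice.

\begin{Prop}\label{KaehlerProp}
For this choice of $\Gamma$ and $\gamma$, no subgroup of finite index in
$\pi_1(M_j)$ is the fundamental group of a compact K\"ahler manifold.
\end{Prop}

\pf Let $D\subset I^*$ be the set of the twelve facets adjacent to a given
one, and $W_D\subset W$ the subgroup generated by their reflections. It acts
on the hyperplane of the given facet as the reflection group of a right-angled
dodecahedron. So it is a cocompact lattice in the isometry group of $H^3$.

Since $\gamma$ moves every unit quaternion through the angle $2\pi/3$, the
sets $D$, $\gamma D$ and $\gamma^2D$ have mutual angular distance at least
$\frac{2\pi}{3}-\frac{2\pi}{5}>\frac\pi5$. They are therefore disjoint, and no
facet in one of them is adjacent to a facet in another. It follows that
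\[
\rho(\gamma)=1,\qquad \rho(s_{\gamma^mu})=s_u\quad(u\in D),\qquad
\rho(s_u)=1\quad(u\notin D\cup\gamma D\cup\gamma^2D)
\]
respects all relations and defines a retraction
$\rho:W\rtimes\langle\gamma\rangle\to W_D$.

The regular part of $O_j$ has fundamental group $\Gamma_j$, and $X_3$ is
simply connected. By van Kampen's theorem, $\pi_1(M_j)$ is the quotient of
$\Gamma_j$ by the subgroup generated by its elements of finite order. These
are conjugate to powers of $\gamma$, so $\rho$ descends to $\pi_1(M_j)$.

Let $G\subset\pi_1(M_j)$ have finite index, and let $\Gamma'\subset\Gamma_j$
be its preimage. Choose a torsion-free subgroup $\Pi$ of finite index in
$W_D\cap\Gamma'$, and put $G'=G\cap\rho^{-1}(\Pi)$. Then $G'$ has finite index
in $G$, and the composition $\Pi\to G'\to\Pi$ is the identity.

Suppose that $G$ is a K\"ahler group. Then $G'=\pi_1(Y)$ for a compact
K\"ahler manifold $Y$, and $\rho$ is induced by a map from $Y$ to the compact
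hyperbolic manifold $\Pi\backslash H^3$. By a theorem of Carlson and Toledo
\cite[Thm.\ 7.1]{CT}, every continuous map from a compact K\"ahler manifold to
a compact real hyperbolic manifold is homotopic to a map which factors through
a circle or a compact Riemann surface. So the identity of $\Pi$ factors
through a group of cohomological dimension at most $2$. This is impossible,
since $H^3(\Pi;\bZ_2)\neq0$. \qed

Corollary \ref{introCor} follows from Theorem \ref{mainThm}, applied to this
lattice, and Proposition \ref{KaehlerProp}.

\end{document}
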